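\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defin}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{setup}[thm]{Setup}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\add}{add}
\DeclareMathOperator{\coh}{coh}
\DeclareMathOperator{\refl}{ref}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\wt}{wt}
\newcommand{\RHom}{\mathbf{R}\mathrm{Hom}}
\newcommand{\Db}{\mathrm{D^b}}
\newcommand{\Kb}{\mathrm{K^b}}
\newcommand{\aff}{\mathrm{aff}}
\newcommand{\Lotimes}{\otimes^{\mathbf{L}}}
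\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\bX}{\mathbb{X}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}
\title{\textsc{Schobers and Singularities in the Grothendieck Web of Flops}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\g$ be a complex semisimple Lie algebra, so that by Bezrukavnikov--Riche the affine braid group acts on the derived category of the Grothendieck resolution. Bondal, Kapranov and Schechtman predicted that this action extends to a perverse schober, both on the dual Cartan subalgebra and on the dual torus. We prove this for every $\g$. The category on each face is the perfect derived category of an explicit endomorphism ring, and opposite faces give $4$-periodic semiorthogonal decompositions.

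We also show that the proposed commutative constructions fail in general. First, for $\mathfrak{sl}_n$ with $n\geq 16$, the principal components of the fibre products of the flops do not give a schober. Second, for $n\geq 32$, neither does any common resolution of the flops. The reason for the latter is that some component of the Grothendieck--Steinberg variety does not have rational singularities. As applications of the construction, we obtain schobers for the Springer resolution and for the minimal models of an isolated compound Du Val singularity.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Setting}
The crepant resolutions of a singularity are often indexed by the chambers of a real hyperplane arrangement, and the flop functors then form a local system of categories on the complexified complement. It is natural to ask what should sit over the hyperplanes themselves. The expected answer is a \emph{perverse schober} \cite{KS2}: a category for every face, subject to categorical versions of the relations that describe perverse sheaves in \cite{KS1}.

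The basic example comes from Lie theory. Let $\g$ be semisimple, with Cartan algebra $\h$, Weyl group $W$ and weight lattice $\bX$, and consider the Grothendieck resolution
\[
\pi\colon X:=\widetilde{\g}\to Z:=\g\times_{\h/W}\h=\Spec R .
\]
The flops of $\pi$ are the $Z$-schemes $X_w:=(X,w\circ\pi)$, one for each Weyl chamber. By \cite{BR} the flop functors and the line bundles generate an action of the affine braid group on $\Db(\coh X)$. The following is put forward in \cite[Introduction, \S C]{BKS}.

\begin{conj}[Bondal--Kapranov--Schechtman]\label{BKS conj}
The local system given by the braid group action extends naturally to a perverse schober on $\h^*$, smooth with respect to the coroot arrangement. The affine braid group action extends to a perverse schober on the dual torus $\h^*/\bX$.
\end{conj}

The candidate in \cite{BKS}, called the \emph{flober}, attaches to a face $C$ the derived category of a fibre product $X_C$ of the flops around $C$. These varieties are singular, and partial desingularisations of them are also considered there. For $\mathfrak{sl}_2$ the flober is the Atiyah flop. For $\mathfrak{sl}_3$, Schubert's variety of complete triangles gives a diagram of smooth varieties, for which all the schober axioms but one are verified in \cite{BKS}.

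There are positive results in neighbouring situations. A single flop with one-dimensional fibres gives a spherical pair \cite{BB}, and certain GIT wall crossings give schobers on Riemann surfaces \cite{D}. The closest work in higher rank is that of \v{S}penko--Van den Bergh \cite{SV}, who build schobers for quotients of quasi-symmetric representations, using windows in the derived category of the quotient stack.

In this paper we prove \ref{BKS conj} in all types, by a noncommutative construction that needs no GIT presentation. We then show that the commutative candidates fail for $\mathfrak{sl}_n$ with $n$ large.

\subsection{Overview of the Construction}
Let $\cH_{\aff}$ be the affine coroot arrangement in $\bX\otimes\mathbb{R}$, with fundamental alcove $A_0$, and set $W_{\aff}:=W\ltimes\bX$. As in \cite{SV}, a schober on the dual torus means an $\bX$-equivariant $\cH_{\aff}$-schober. Its faces around the origin give a schober on $\h^*$.

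\medskip
\textbf{Step 1: Alcoves.} The group $W_{\aff}$ acts on reflexive $R$-modules, with $W$ acting by ring automorphisms and $\bX$ by reflexive tensor product. Let $M$ be the module of global sections of the Bezrukavnikov--Mirkovi\'c tilting bundle on $X$. To the alcove $A=xA_0$ we attach the module $M_A:=xM$.

\medskip
\textbf{Step 2: Faces.} For any face $C$ we set
\[
M_C:=\bigoplus_{A\geq C}M_A,\qquad \Lambda_C:=\End_R(M_C),\qquad \cE_C:=\Kb(\add M_C)\simeq\Perf\Lambda_C,
\]
where the sum is over the alcoves whose closure contains $C$. Thus the fibre product of varieties is replaced by the direct sum of modules.

\begin{thm}[={\ref{main}}]\label{main intro}
For every semisimple $\g$, the categories $\cE_C$ and their inclusions form an $\cH_{\aff}$-schober, which is equivariant for $\bX$ and for $W$. Further
\begin{enumerate}
\item On the alcoves it is the Bezrukavnikov--Riche local system.
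\item On a wall of the dominant chamber it is the subcategory generated by the two flops inside the derived category of their common blowup.
\item Any two opposite faces give a $4$-periodic semiorthogonal decomposition.
\item Over the locus where $\pi$ is an isomorphism, every $\Lambda_C$ is Morita equivalent to the structure sheaf.
\end{enumerate}
In particular, \ref{BKS conj} is true.
\end{thm}

Parts (2) and (4) say that the extension is birational in the way that \cite{BKS} intend. Part (3) is stronger than the schober axioms, and is false even for the flober of the Atiyah flop \cite[\S3]{SV}.

\subsection{Applications to Flobers}
Let $\Gamma_w\subset X\times X$ be the closure of the graph of the birational automorphism $w\in W$. The $\Gamma_w$ are the irreducible components of $X\times_{\g}X$. They are Cohen--Macaulay \cite{BR} and normal \cite{BHS}, and they serve as local models for the trianguline variety \cite{BHS}. The next result may thus be of independent interest.

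\begin{thm}[={\ref{not rational}}]\label{not rational intro}
If $\g=\mathfrak{sl}_n$ with $n\geq 32$, then some $\Gamma_w$ does not have rational singularities.
\end{thm}

This rules out every higher analogue of the space of complete triangles as a source of schobers. A separate argument rules out the singular varieties $X_C$, by which we always mean the principal components of the fibre products.

\begin{thm}[={\ref{no smooth flober}, \ref{no flober}}]\label{no flober intro}
Suppose that $\g=\mathfrak{sl}_n$.
\begin{enumerate}
\item If $n\geq 32$ and $Y$ is a proper birational model of $Z$ with rational singularities that dominates all the $X_w$, then pullback and pushforward through $Y$ are not the transport functors of any schober.
\item If $n\geq 16$, then the derived categories of the $X_C$, with pullback and pushforward, do not form a schober.
\end{enumerate}
\end{thm}

\subsection{Generalities}
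The construction uses only the two conditions in \ref{module setup}, so it applies to other webs of flops; see \S\ref{applications}. The bounds $16$ and $32$ are not claimed to be optimal. We do not decide whether the commutative diagrams are schobers in small rank, and in particular the remaining axiom for $\mathfrak{sl}_3$ in \cite{BKS} is not addressed.

\subsection{Notation and Conventions}
We work over $\mathbb{C}$, and modules over noncommutative rings are right modules. For an object $M$ of an additive category, $\add M$ consists of the summands of finite sums of copies of $M$, and $\Kb$ denotes the bounded homotopy category. A tilting bundle is a vector bundle that generates the derived category and has no higher self-extensions. In a semiorthogonal decomposition $\langle\mathcal{C},\mathcal{D}\rangle$ we have $\Hom(\mathcal{D},\mathcal{C})=0$.

\section{General Preliminaries}

This section fixes notation and states the results that we quote.

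\subsection{Arrangements and Schobers}
Let $\cH$ be a locally finite arrangement of affine hyperplanes in a real vector space. Faces are relatively open, and $C'\leq C$ means that $C'$ lies in the closure of $C$. The letters $A,B,D$ always denote chambers. A triple of faces $(C_1,C_2,C_3)$ is \emph{collinear} if the three have a common face, and there are points $c_i\in C_i$ with $c_2\in[c_1,c_3]$.

\begin{defin}[{\cite[\S3]{BKS}, \cite[\S3]{SV}}]\label{schober def}
An \emph{$\cH$-schober} consists of a triangulated category $\cE_C$ for each face, together with exact functors $\delta_{CC'}\colon\cE_C\to\cE_{C'}$ for $C'\leq C$. These are transitive up to coherent isomorphism, have right adjoints $\gamma_{C'C}$, and satisfy the following.
\begin{enumerate}
\item[(M)] The unit $\mathrm{Id}\to\gamma_{C'C}\delta_{CC'}$ is an isomorphism. Hence the \emph{transport} $\varphi_{C_1C_2}:=\gamma_{C'C_2}\delta_{C_1C'}$ does not depend on the choice of $C'\leq C_1,C_2$.
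\item[(I)] If $C_1\neq C_2$ span the same affine subspace and share a facet, then $\varphi_{C_1C_2}$ is an equivalence.
\item[(T)] If $(C_1,C_2,C_3)$ is collinear, then the counit induces an isomorphism $\varphi_{C_2C_3}\varphi_{C_1C_2}\to\varphi_{C_1C_3}$.
\end{enumerate}
\end{defin}

We call $C_1$ and $C_2$ \emph{opposite at $C$} if $C<C_1,C_2$ and $(C_1,C,C_2)$ is collinear. Opposite faces lie in the same hyperplanes, and the faces in (I) are opposite at their common facet. We say that $B$ is \emph{between} $A$ and $D$ if no hyperplane separates $B$ from both $A$ and $D$.

For a face $C$ and a chamber $D$, the \emph{Tits product} $CD\geq C$ is the chamber first entered when moving in a straight line from $C$ towards $D$. It is on the side of $D$ for each hyperplane containing $C$, and on the side of $C$ for every other hyperplane.

\begin{lemma}\label{between}
With notation as above,
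\begin{enumerate}
\item If $A\geq C$, then $CD$ is between $A$ and $D$.
\item If $(C_1,C_2,C_3)$ is collinear, $D\geq C_1$ and $A\geq C_3$, then $C_2D$ is between $A$ and $D$.
\item If $C_1,C_2$ are opposite at $C$, $D\geq C$ and $B\geq C_2$, then $D$ is between $C_1D$ and $B$.
\item If $C_1,C_2$ are opposite and $A\geq C_1$, then $C_1(C_2A)=A$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) A hyperplane separating $A$ from $CD$ contains $C$, so it does not separate $CD$ from $D$.\\
(2) Suppose that $H$ separates $C_2D$ from $D$. Then $c_2$ is strictly on the side of $C_2D$, whilst $c_1$ is on $H$ or on the side of $D$. Hence $c_3$, and so also $A$, is on the side of $C_2D$.\\
(3) Suppose that $H$ separates $C_1D$ from $D$. Then $H$ contains $C$, and $C_1$ is strictly on the side opposite to $D$. Hence $C_2$, and so also $B$, is on the side of $D$.\\
(4) This holds since $C_1$ and $C_2$ lie in the same hyperplanes.
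\end{proof}

\subsection{The Grothendieck Resolution}
Let $G$ be the simply connected group with Lie algebra $\g$, and let $\cB$ be the flag variety, so $X=\{(x,\mathfrak{b})\in\g\times\cB\mid x\in\mathfrak{b}\}$. The variety $Z$ is normal, and $\pi$ is projective. It is an isomorphism over the open set $U$ where $x$ is regular, and the complement of $U$ has codimension at least two in both $X$ and $Z$. Hence reflexive sheaves on $X$, reflexive sheaves on $U$ and reflexive $R$-modules form the same category, denoted $\refl R$. The group $W$ acts on $Z$, preserving $U$, and $\Gamma_w\subset X\times X$ is the closure of $\{(u,wu)\mid u\in U\}$.

\begin{thm}[{\cite[\S1.5, \S2]{BR}, \cite[\S2.2, \S2.3]{BHS}}]\label{Steinberg}
The scheme $X\times_{\g}X$ is reduced of pure dimension $\dim\g$, and its irreducible components are the $\Gamma_w$. Each $\Gamma_w$ is normal, and $\Gamma_s$ is smooth when $s$ is a simple reflection.
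\end{thm}

\subsection{Braids and Tilting}
For $z\in W_{\aff}$, let $\ell(z)$ be the number of hyperplanes separating $A_0$ from $zA_0$. The extended affine braid group has generators $T_z$, with relations $T_yT_z=T_{yz}$ whenever $\ell(y)+\ell(z)=\ell(yz)$. Write $t_\lambda$ for translation by $\lambda\in\bX$. The assignment $\theta_\lambda:=T_{t_\lambda}$ for dominant $\lambda$ extends to a homomorphism on all of $\bX$. Line bundles are normalised so that $\cO(\lambda)$ is ample when $\lambda$ is regular dominant.

\begin{thm}[{\cite[\S1.6, \S2]{BR}}]\label{BR thm}
The extended affine braid group acts on $\Db(\coh X)$ by integral functors, up to isomorphism of kernels. The element $\theta_\lambda$ acts by $-\otimes\cO(\lambda)$, and for $w\in W$ the element $T_w$ has kernel $\cO_{\Gamma_w}$.
\end{thm}

Over $U$ the functor $T_w$ becomes $w_*$. So on $U$, and hence on $\refl R$, the action factors through $W_{\aff}$. We write this action as $N\mapsto xN$.

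\begin{thm}[{\cite[\S1.5]{BM}}]\label{BM thm}
There is a tilting bundle $\cV$ on $X$ such that $\Ext^i_X(\cV,T_z\cV)=0$ for all $i>0$ and all $z\in W_{\aff}$.
\end{thm}

Depending on conventions, $\cV$ is the projective generator of the exotic t-structure in \cite{BM} or its dual. The vanishing is braid positivity, which says that every $T_z$ is right exact. If $\ell(\omega)=0$ then both $T_\omega$ and its inverse are right exact, so
\begin{equation}\label{omega}
\add T_\omega\cV=\add\cV .
\end{equation}

\section{Modules and Schobers}

The purpose of this section is to produce a schober from a family of objects indexed by chambers. No geometry is needed.

\begin{setup}\label{module setup}
Let $\cA$ be an idempotent complete additive category, with an object $M_A$ for each chamber of $\cH$. Set $\Lambda_A:=\End(M_A)$ and $H_{AB}:=\Hom(M_A,M_B)$, and assume that
\begin{enumerate}
\item[(a)] For all $A$ and $B$, the functor $-\Lotimes_{\Lambda_B}H_{AB}\colon \mathrm{D}(\Lambda_B)\to \mathrm{D}(\Lambda_A)$ is an equivalence.
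\item[(b)] If $B$ is between $A$ and $D$, then composition $H_{BD}\Lotimes_{\Lambda_B}H_{AB}\to H_{AD}$ is an isomorphism.
\end{enumerate}
For a face $C$, set $M_C:=\bigoplus_{A\geq C}M_A$, $\Lambda_C:=\End(M_C)$ and $\cE_C:=\Kb(\add M_C)$.
\end{setup}

Conditions (a) and (b) depend only on the categories $\add M_A$. Every $\cE_C$ is a full subcategory of $\cE:=\Kb(\add\{M_A\}_A)$, and $\cE_C\subseteq\cE_{C'}$ when $C'\leq C$. The functor $\Hom^\bullet(M_C,-)$ identifies $\cE_C$ with $\Perf\Lambda_C$. In particular $\cE_C$ is idempotent complete, and it is the thick subcategory generated by the $\cE_A$ with $A\geq C$.

\subsection{Adjoints}
We do not assume that $\Lambda_C$ has finite global dimension, so the existence of adjoints needs an argument.

\begin{prop}\label{adjoints}
In the setup of \ref{module setup}, each inclusion $\cE_C\subseteq\cE$ has a right adjoint $\gamma_C$. Further, for $P\in\cE_D$,
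\begin{enumerate}
\item $\gamma_A$ restricts to an equivalence $\cE_D\to\cE_A$.
\item If $B$ is between $A$ and $D$, then the cone of the counit $\gamma_BP\to P$ lies in $\cE_A^\perp$.
\item $\gamma_CP\cong\gamma_{CD}P$, compatibly with the counits.
\end{enumerate}
\end{prop}
\begin{proof}
Suppose that $P\in\cE$, and that $\Hom^\bullet(M_C,P)$ is a perfect complex of $\Lambda_C$-modules. Then there is some $Q\in\cE_C$ and a quasi-isomorphism $\Hom^\bullet(M_C,Q)\to\Hom^\bullet(M_C,P)$. By Yoneda this comes from a chain map $Q\to P$, whose cone lies in $\cE_C^\perp$. Hence the adjoint is defined at $P$, with value $Q$. Since perfect complexes form a thick subcategory, to construct $\gamma_C$ it suffices to check perfectness when $P$ belongs to some $\cE_D$.

First suppose that $C=A$ is a chamber. For $P\in\cE_D$ we have
\[
\Hom^\bullet(M_A,P)=\Hom^\bullet(M_D,P)\otimes_{\Lambda_D}H_{AD}.
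\]
By (a) this is perfect, so $\gamma_A$ exists. On $\cE_D$ it is the restriction of the equivalence in (a) to perfect complexes, which proves (1). For (2) we may assume that $P=M_D$. Applying $\Hom^\bullet(M_A,-)$ to the counit then gives exactly the map in (b).

Now let $C$ be arbitrary and $P\in\cE_D$. The object $\gamma_{CD}P$ lies in $\cE_C$. By (2) and \ref{between}(1), the cone of $\gamma_{CD}P\to P$ lies in $\cE_A^\perp$ for all $A\geq C$, and thus in $\cE_C^\perp$. Hence $\Hom^\bullet(M_C,P)$ is perfect, so $\gamma_C$ exists and (3) holds.
\end{proof}

\subsection{Opposite Faces}
The next lemma controls both the invertibility axiom and the periodicity.

\begin{lemma}\label{opposite}
In the setup of \ref{module setup}, suppose that $C_1$ and $C_2$ are opposite at $C$. Then for all $P\in\cE_C$ and $Q\in\cE_{C_2}$, the counit induces an isomorphism
\[
\Hom(P,Q)\to\Hom(\gamma_{C_1}P,Q).
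\]
\end{lemma}
\begin{proof}
Passing to generators, we may assume that $P\in\cE_D$ and $Q\in\cE_B$, where $D\geq C$ and $B\geq C_2$. Set $A:=C_1D$, so $\gamma_{C_1}P=\gamma_AP$ by \ref{adjoints}(3). The counits give a commutative square
\[
\begin{array}{ccc}
\Hom(P,\gamma_DQ)&\longrightarrow&\Hom(\gamma_AP,\gamma_DQ)\\
\downarrow&&\downarrow\\
\Hom(P,Q)&\longrightarrow&\Hom(\gamma_AP,Q).
\end{array}
\]
The left map is bijective by adjunction. The right map is bijective by \ref{adjoints}(2), since $D$ is between $A$ and $B$ by \ref{between}(3). By adjunction the top map is the action of $\gamma_A$ on morphisms in $\cE_D$, which is bijective by \ref{adjoints}(1). Hence so is the bottom map.
\end{proof}

The following is the main result of this section.

\begin{thm}\label{abstract schober}
In the setup of \ref{module setup},
\begin{enumerate}
\item The categories $\cE_C$, with the inclusions as the functors $\delta$, form an $\cH$-schober. The transport $\cE_B\to\cE_A$ is $-\Lotimes_{\Lambda_B}H_{AB}$.
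\item If $C_1,C_2$ are opposite at $C$, and $\cN_i:=\cE_{C_i}^\perp\cap\cE_C$, then
\[
\cE_C=\langle\cN_1,\cE_{C_1}\rangle=\langle\cE_{C_1},\cN_2\rangle=\langle\cN_2,\cE_{C_2}\rangle=\langle\cE_{C_2},\cN_1\rangle.
\]
\end{enumerate}
\end{thm}
\begin{proof}
(1) The inclusions are strictly transitive and fully faithful, and they have right adjoints by \ref{adjoints}. So (M) holds, and $\varphi_{C_1C_2}$ is the restriction of $\gamma_{C_2}$ to $\cE_{C_1}$. For chambers this was computed in the proof of \ref{adjoints}.

For (T), we must show that the cone of $\gamma_{C_2}P\to P$ lies in $\cE_A^\perp$ whenever $P\in\cE_{C_1}$ and $A\geq C_3$. We may assume that $P\in\cE_D$ with $D\geq C_1$. Then $\gamma_{C_2}P=\gamma_{C_2D}P$, so this follows from \ref{between}(2) and \ref{adjoints}(2).

For (I), let $C_1$ and $C_2$ be any pair of opposite faces. For $P,Q\in\cE_{C_2}$, by \ref{opposite} and adjunction
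\[
\Hom(P,Q)\cong\Hom(\gamma_{C_1}P,Q)\cong\Hom(\gamma_{C_1}P,\gamma_{C_1}Q),
\]
so $\gamma_{C_1}\colon\cE_{C_2}\to\cE_{C_1}$ is fully faithful. Its image is thick, since $\cE_{C_2}$ is idempotent complete. If $A\geq C_1$, then by \ref{between}(4) and \ref{adjoints} the functor takes $\cE_{C_2A}$ onto $\cE_A$. Hence it is an equivalence.\\
(2) The first and third decompositions express the existence of the adjoints, so by symmetry it suffices to prove the fourth. By \ref{opposite}, $\Hom(\cN_1,\cE_{C_2})=0$. Given $P\in\cE_C$, by the previous paragraph there is $Q\in\cE_{C_2}$ with $\gamma_{C_1}P\cong\gamma_{C_1}Q$. By \ref{opposite}, the resulting map $\gamma_{C_1}P\to Q$ extends to a map $P\to Q$. This becomes an isomorphism after applying $\gamma_{C_1}$, so its cone lies in $\cN_1$.
\end{proof}

\section{The Grothendieck Schober}

We now verify \ref{module setup} for $\cH_{\aff}$, with $\cA=\refl R$. Set $M:=H^0(\cV)$. By \eqref{omega}, the category $\add xM$ depends only on the alcove $xA_0$. For each alcove $A$ we choose $x$ with $A=xA_0$, and set $M_A:=xM$.

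\subsection{Bundles on Alcoves}
Write $A\preceq B$ if, for every hyperplane $\langle\alpha^\vee,-\rangle=k$ with $\alpha>0$ that separates them, $B$ is on the side where $\langle\alpha^\vee,-\rangle>k$. Given any $A$ and $B$, pick $a\in A$, $b\in B$ and $w\in W$ with $w(b-a)$ dominant. This shows that
\begin{equation}\label{rotate}
wA\preceq wB\quad\mbox{for some }w\in W.
\end{equation}

If $A_0\preceq xA_0\preceq yA_0$ then $\ell(y)=\ell(x)+\ell(x^{-1}y)$, so $T_y=T_xT_{x^{-1}y}$. It follows that the braid
\[
b_x:=\theta_\mu^{-1}T_{t_\mu x}
\]
is independent of $\mu$, provided that $t_\mu xA_0$ is in the dominant chamber. It lifts $x$, we have $b_{t_\lambda}=\theta_\lambda$, and
\begin{equation}\label{walk}
b_y=b_xT_{x^{-1}y}\quad\mbox{whenever }xA_0\preceq yA_0 .
\end{equation}
Set $\cV_x:=b_x\cV$. These objects appear in \cite[\S1.8]{BM}, and we include a proof of the properties that we need.

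\begin{prop}\label{bundles}
With notation as above,
\begin{enumerate}
\item $\cV_x$ is a tilting bundle, and $H^0(\cV_x)\cong xM$.
\item If $xA_0\preceq yA_0$, then $\RHom_X(\cV_x,\cV_y)\cong\Hom_R(xM,yM)$.
\item For all $z\in W_{\aff}$, the complex $\RHom_X(\cV,T_z\cV)$ lies in degree zero, and restriction to $U$ identifies it with $\Hom_R(M,zM)$.
\end{enumerate}
\end{prop}
\begin{proof}
By \eqref{walk} and \ref{BM thm},
\begin{equation}\label{vanish}
\Ext^{>0}_X(\cV_x,\cV_y)=0\quad\mbox{whenever }xA_0\preceq yA_0.
\end{equation}
(1) Let $\rho$ be a regular dominant weight. For $k\gg0$ we have $A_0-k\rho\preceq xA_0\preceq A_0+k\rho$, so by \eqref{vanish}
\[
\Ext^{>0}_X(\cV(-k\rho),\cV_x)=0=\Ext^{>0}_X(\cV_x,\cV(k\rho)).
\]
Since $\cO(\rho)$ is ample and $X$ is projective over an affine variety, Serre's theorems show that neither $\cV_x$ nor its derived dual has cohomology sheaves in positive degree. A perfect complex with this property is a vector bundle. It is tilting since $b_x$ is an equivalence, and its restriction to $U$ corresponds to $xM$ since $b_x$ lifts $x$.\\
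(2) Morphisms between vector bundles can be computed on $U$, so this follows from (1) and \eqref{vanish}.\\
(3) By \eqref{rotate} there is $w\in W$ with $wA_0\preceq wzA_0$. By \eqref{walk}, the equivalence $b_w$ takes the pair $(\cV,T_z\cV)$ to $(\cV_w,\cV_{wz})$. It is compatible with restriction to $U$, so (2) applies.
\end{proof}

\begin{cor}\label{setup holds}
The modules $M_A$ satisfy \ref{module setup}.
\end{cor}
\begin{proof}
Suppose that $B$ is between $A$ and $D$. Conditions (a) and (b) are invariant under the action of $W$ on $\refl R$, so by \eqref{rotate} we may assume that $A\preceq D$. This forces $A\preceq B\preceq D$. Write $\cV_A,\cV_B,\cV_D$ for the corresponding tilting bundles. By \ref{bundles}(2), $H_{AD}=\RHom_X(\cV_A,\cV_D)$, which gives (a) for the arbitrary pair $A,D$. Likewise the map in (b) is the composition map
\[
\RHom_X(\cV_B,\cV_D)\Lotimes_{\Lambda_B}\RHom_X(\cV_A,\cV_B)\to\RHom_X(\cV_A,\cV_D),
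\]
which is an isomorphism since $\cV_B$ is tilting.
\end{proof}

\subsection{Proof of the Conjecture}
For $x\in W_{\aff}$, consider the equivalence
\[
\Psi_x\colon\cE_{xA_0}\xrightarrow{\,x^{-1}}\Kb(\add M)=\Kb(\add\cV)\xrightarrow{\sim}\Db(\coh X).
\]

\begin{thm}\label{main}
The categories $\cE_C$ form an $\cH_{\aff}$-schober, which is equivariant for $\bX$ and for $W$. Further
\begin{enumerate}
\item Under $\Psi_y$ and $\Psi_x$, the transport $\cE_{yA_0}\to\cE_{xA_0}$ is $T_{x^{-1}y}$.
\item If $C$ is the wall of $A_0$ fixed by a simple reflection $s\in W$, then $\cE_C$ is equivalent to the thick subcategory of $\Db(\coh\Gamma_s)$ generated by the pullbacks along the two projections $p_1,p_2\colon\Gamma_s\to X$.
\item Opposite faces give the decompositions in \ref{abstract schober}\textnormal{(2)}.
\item Over $U$, every $\Lambda_C$ is the endomorphism algebra of a nonzero vector bundle.
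\end{enumerate}
\end{thm}
\begin{proof}
The schober axioms and (3) follow from \ref{abstract schober} and \ref{setup holds}. The groups $\bX$ and $W$ each act coherently on $\Kb(\refl R)$, by tensor product and by pushforward respectively. An element $x$ of either group takes $\cE_C$ to $\cE_{xC}$. Since the functors $\delta$ are inclusions, this gives the equivariant structures.\\
(1) Set $z:=x^{-1}y$. On $\Perf\End_R(M)$, the transport is derived tensor product with the bimodule $\Hom_R(xM,yM)\cong\Hom_R(M,zM)$. The integral functor $T_z$ is derived tensor product with the bimodule complex $\RHom_X(\cV,T_z\cV)$. These agree by \ref{bundles}(3), since restriction to $U$ respects both module structures.\\
(2) The $p_i$ are proper birational morphisms of smooth varieties, so $\RHom(p_i^*\cV,p_i^*\cV)=\End_X(\cV)$. For $i\neq j$, adjunction and the symmetry of $\Gamma_s$ give $\RHom(p_i^*\cV,p_j^*\cV)=\RHom_X(\cV,T_s\cV)$. Hence by \ref{bundles}(3) the bundle $p_1^*\cV\oplus p_2^*\cV$ has no higher self-extensions, and restriction to $U$ identifies its endomorphism ring with $\End_R(M\oplus sM)$. So it generates a thick subcategory equivalent to $\cE_C$.\\
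(4) This is immediate from \ref{bundles}(1).
\end{proof}

\begin{example}
For $\g=\mathfrak{sl}_2$ the ring $R$ is the conifold, and $\cV=\cO\oplus\cO(1)$. Set $I_k:=H^0(\cO(k))$. The alcove $(k,k+1)$ carries the module $I_k\oplus I_{k+1}$, and the point $k$ carries the category $\Perf\End_R(I_{k-1}\oplus I_k\oplus I_{k+1})$. These are the window categories used for the Atiyah flop in \cite{D,SV}.
\end{example}

\section{Singularities and Flobers}

In this section $\g=\mathfrak{sl}_n$, and $\cH$ is the finite coroot arrangement. We show that the noncommutative rings above cannot in general be replaced by the varieties $X_C$, nor by resolutions of them.

\subsection{Graph Closures}
The strategy is to find a slice of $X\times_{\g}X$ that is a cone, whose degree is too large to be shared among $n!$ components with rational singularities. We use the following result of Flenner and Watanabe \cite{F,Wa}: a positively graded ring with rational singularities is Cohen--Macaulay, with negative $a$-invariant.

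\begin{thm}\label{not rational}
If $n\geq 32$, then some $\Gamma_w$ does not have rational singularities.
\end{thm}
\begin{proof}
Replacing $\mathfrak{sl}_n$ by $\mathfrak{gl}_n$ multiplies each $\Gamma_w$ by $\mathbb{A}^1$, so we work with $\mathfrak{gl}_n$. If $w$ lies in the Weyl group of the Levi quotient $\mathfrak{l}$ of a standard parabolic $P$, then $\Gamma_w=G\times^P(\mathfrak{p}\times_{\mathfrak{l}}\Gamma_w^{\mathfrak{l}})$. This is locally the product of $\Gamma^{\mathfrak{l}}_w$ with an affine space. Hence we may assume that $n=2m$ with $m=16$.

Suppose that every $\Gamma_w$ has rational singularities. The scheme $X\times_{\g}X$ parameterises triples $(x,F,F')$ where $x$ preserves the complete flags $F$ and $F'$. It is Zariski locally trivial over the choice of $F$, as is each $\Gamma_w$. So we fix $F$ to be the standard flag of $\mathbb{C}^{2m}=V_1\oplus V_2$, where $V_1=F_m$. By \ref{Steinberg} the resulting fibre is reduced of pure dimension $2m^2+m$, and its $(2m)!$ components have rational singularities.

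Let $Q$ be the following open subset of this fibre. We require $F'_m$ to be the graph of a map $y\colon V_1\to V_2$, and we require the flags $G_1,G_2$ induced by $F'$ on $V_1,V_2$ to be opposite to the standard ones. Write $x=\left(\begin{smallmatrix}a&b\\0&d\end{smallmatrix}\right)$, with $a$ and $d$ upper triangular. Conjugating by $\left(\begin{smallmatrix}1&0\\y&1\end{smallmatrix}\right)$ shows that the equations of $Q$ are
\begin{gather}
a+by\mbox{ preserves }G_1,\qquad d-yb\mbox{ preserves }G_2,\label{linear}\\
dy-ya-yby=0.\label{quadric}
\end{gather}

Regard $p=(b,G_1,G_2)$ as a parameter, which runs through an affine space of dimension $2m^2-m$. For fixed $p$, the equations \eqref{linear} are linear in $(a,d,y)$. They are independent because the flags are opposite, so they define a vector space of dimension $m^2+2m$. In this space, the fibre $Q_p$ is cut out by the $m^2$ homogeneous quadrics \eqref{quadric}. For general $p$ it is reduced of dimension $(2m^2+m)-(2m^2-m)=2m$. Thus $Q_p$ is a complete intersection cone, of degree $2^{m^2}$.

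By generic smoothness and generic flatness, applied to a resolution, rational singularities pass to general fibres. Hence for general $p$ the scheme $Q_p$ is a union of at most $(2m)!$ cones $\Spec S$ of dimension $2m$, each with rational singularities. Choose $2m$ linear forms that are a system of parameters on $Q_p$. The quotient of $\cO(Q_p)$ by these forms has Hilbert series $(1+t)^{m^2}$, and it surjects onto the corresponding quotient $\overline{S}$ of $S$. Since $S$ is Cohen--Macaulay, $\deg S=\dim_{\mathbb{C}}\overline{S}$, and the top degree of $\overline{S}$ is $a(S)+2m\leq 2m-1$. Summing over the components gives
\[
2^{m^2}\leq(2m)!\sum_{i=0}^{2m-1}\binom{m^2}{i}.
\]
This is false for $m=16$. Indeed $32!<2^{118}$, and since $7^5>2^{14}$,
\[
\sum_{i=0}^{31}\binom{256}{i}\leq 7^{31}\Bigl(1+\frac17\Bigr)^{256}=\frac{2^{768}}{7^{225}}<2^{138}.\qedhere
\]
\end{proof}

\begin{cor}\label{no smooth flober}
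Suppose that $n\geq32$, and that $Y$ is a variety with rational singularities, equipped with proper birational $Z$-morphisms $p_w\colon Y\to X_w$ for all $w\in W$. Then no $\cH$-schober has the derived categories of the $X_w$ on its chambers and the functors $\mathbf{R}p_{w*}\circ\mathbf{L}p_v^*$ as its transports.
\end{cor}
\begin{proof}
Suppose that there is one. The pair $(p_v,p_w)$ maps $Y$ properly and birationally onto $\Gamma_{w^{-1}v}$. For adjacent chambers this is the smooth variety $\Gamma_s$, so the transport is $T_s$.

Fix $w\in W$. A general line segment from the chamber $1$ to the chamber $w^{-1}$ passes through a minimal gallery. Applying (T) repeatedly along it shows that the transport between the two ends is $T_w$. Hence by \ref{BR thm}, if $f\colon Y\to\Gamma_w$ is the natural map, the kernels $\mathbf{R}f_*\cO_Y$ and $\cO_{\Gamma_w}$ define isomorphic functors.

Let $\cL$ be ample on $X$. Apply both functors to $\cL^k$, tensor by $\cL^k$ and take cohomology. For $k\gg0$ and $i>0$, Serre vanishing gives
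\[
H^0\bigl(\Gamma_w,\mathbf{R}^if_*\cO_Y\otimes(\cL\boxtimes\cL)^k\bigr)\cong H^i\bigl(\Gamma_w,(\cL\boxtimes\cL)^k\bigr)=0,
\]
so $\mathbf{R}^if_*\cO_Y=0$. Since $\Gamma_w$ is normal and $Y$ has rational singularities, so does $\Gamma_w$. As $w$ was arbitrary, this contradicts \ref{not rational}.
\end{proof}

\subsection{Fibre Products: Reduction to the Subregular Slice}
For a face $C$, let $X_C$ be the closure of $U$ in the fibre product over $Z$ of the $X_w$ whose chambers satisfy $w\geq C$. For $C'\leq C$ there is a projection $l\colon X_{C'}\to X_C$, and axiom (M) for the flober requires that $\mathbf{R}l_*\cO=\cO$.

We recall the classical description of the simultaneous resolution in type $A$ \cite{Sl}, \cite[\S4]{KM}. If $\cS\subset\g$ is a Slodowy slice at a subregular nilpotent, then $G\times\cS\to\g$ is smooth, and
\[
Z\times_{\g}\cS\cong\{uv=z_1\cdots z_n\}\subset\mathbb{A}^{n+2},
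\]
with $W$ permuting the $z_i$. For $I\subseteq\{1,\hdots,n\}$, set $z_I:=\prod_{i\in I}z_i$ and $f_I:=u/z_I$. Then $X_w\times_{\g}\cS$ is the closure of the graph of the rational maps $f_I$ to $\mathbb{P}^1$, where $I$ runs through the sets $\{w(1),\hdots,w(k)\}$.

Identify $E:=\{1,\hdots,15\}$ with the edges of the complete graph on six vertices. Let $I_1,\hdots,I_6\subset E$ be the \emph{stars}, so $I_j$ consists of the five edges at the vertex $j$.

\begin{lemma}\label{stars}
There are real weights $\wt(e)$ for $e\in E$, arbitrarily close to $1$, such that the subsets of $E$ of total weight $5$ are precisely the stars.
\end{lemma}
\begin{proof}
Choose the weights generically, subject to each star having weight $5$. If $\wt(I)=5$, then the indicator function $\chi$ of $I$ is an affine combination of those of the stars. Thus $\chi(ij)=a_i+a_j\in\{0,1\}$ for all $i\neq j$, where $\sum a_i=1$.

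Since $2a_i=\chi(ij)+\chi(ik)-\chi(jk)$, either all $a_i$ lie in $\mathbb{Z}$ or all lie in $\frac12+\mathbb{Z}$. At most one is negative. In the second case the two smallest have non-negative sum and the other four are at least $\frac12$, which contradicts $\sum a_i=1$. In the first case a negative $a_i$ would force all the others to be at least $1$, which contradicts $\chi\leq1$. So one $a_i$ is $1$ and the rest are $0$.
\end{proof}

\begin{thm}\label{no flober}
Suppose that $n\geq16$, and let $C'<C$ be the faces of the dominant chamber with stabilisers $S_{16}$ and $S_{15}$ respectively. Then $\mathbf{R}^1l_*\cO_{X_{C'}}\neq0$. In particular, the diagram of the $X_C$ does not satisfy \textnormal{(M)}.
\end{thm}
\begin{proof}
Closures and higher direct images commute with the smooth base change $G\times\cS\to\g$, so we may work over $\cS$. Then $X_C$ is the closure of the graph of the $f_I$, where $I\subseteq E$ or $I=\{1,\hdots,k\}$. For $X_{C'}$ we also allow all $I\subseteq E\cup\{16\}$. Both varieties carry an action of the dense torus with co-ordinates $u,z_1,\hdots,z_n$.

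Take weights as in \ref{stars}, and give the indices $k\geq16$ any positive weights. Define an open set $N\subset X_C$ by the following conditions on the co-ordinates of $X_C$:
\[
f_I\neq\infty\ \mbox{ if }\wt(I)\leq5,\qquad f_I\neq0\ \mbox{ if }\wt(I)\geq5.
\]
Then $N$ is affine and torus invariant, and it does not depend on the weights of the indices $k\geq16$. It suffices to show that $H^1(l^{-1}N,\cO)\neq0$.

Let $J,J'\subset E$ be the triangles on the vertices $\{1,2,3\}$ and $\{4,5,6\}$, and set $\tau:=z_J/z_{J'}$. Counting edges gives
\[
\tau^2=\frac{z_{I_1}z_{I_2}z_{I_3}}{z_{I_4}z_{I_5}z_{I_6}}=\frac{f_{I_4}f_{I_5}f_{I_6}}{f_{I_1}f_{I_2}f_{I_3}} .
\]
Thus $\tau^2$ is a unit on $N$. Also $\wt(J)=\wt(J')$, and this weight is close to $3$.

Set $g:=f_{J\cup\{16\}}$ and $g':=f_{J'\cup\{16\}}$, and cover $l^{-1}N$ by the open sets $N^+:=\{g\neq\infty\}$ and $N^-:=\{g\neq0\}$. Since $g'^2=\tau^2g^2$, both $g$ and $g'$ are units on $N^+\cap N^-$, so $\tau=g'/g$ is regular there. If $H^1(l^{-1}N,\cO)=0$, then by Mayer--Vietoris $\tau\in\cO(N^+)+\cO(N^-)$. By torus invariance both summands are spanned by Laurent monomials, so the monomial $\tau$ is regular on $N^+$ or on $N^-$. We show that it is regular on neither.

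Choose $\wt(16)$ so that no subset of $E\cup\{16\}$ containing $16$ has weight $5$. For real $t>0$ consider the path $u=t^5$, $z_i=t^{\wt(i)}$, and a second path obtained from it by negating $z_e$ for the three edges $e\in J$. As $t\to0$, on both paths $u$, $v$ and all $z_i$ tend to $0$. If $I$ is not a star, then the co-ordinate $f_I$ of $X_{C'}$ has the same limit, $0$ or $\infty$, on both. If $I$ is a star, then it contains either no edges or two edges of $J$, so $f_I=1$ on both. Hence the two paths have the same limit point $q\in l^{-1}N$.

But $\tau=1$ on the first path and $\tau=-1$ on the second, so $\tau$ is not regular at $q$. For small $\wt(16)$ we have $g(q)=0$, so $q\in N^+$. For large $\wt(16)$ we have $g(q)=\infty$, so $q\in N^-$. This is the required contradiction.
\end{proof}

\section{First Applications}\label{applications}

\subsection{The Springer Resolution}
The braid group action of \cite{BR} restricts to the central fibre $T^*\cB$ of $X\to\h$. So does the schober.

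\begin{cor}
The categories $\Perf(\Lambda_C\otimes_{\cO(\h)}\mathbb{C})$ form an $\cH_{\aff}$-schober, equivariant for $\bX$ and for $W$, whose value on each alcove is $\Db(\coh T^*\cB)$.
\end{cor}
\begin{proof}
If $A\preceq B$, then by \ref{bundles}(2) a finite \v{C}ech complex of flat $\cO(\h)$-modules is a right resolution of $H_{AB}$. Hence $H_{AB}$ is flat over $\cO(\h)$, and by \eqref{rotate} this holds for all $A$ and $B$. It follows that (a) and (b) of \ref{module setup} survive applying $-\otimes_{\cO(\h)}\mathbb{C}$ to all morphism spaces in $\add\{M_A\}_A$. Now apply \ref{abstract schober} to the idempotent completion of the resulting category, on which $\bX$ and $W$ still act. The ring $\Lambda_A\otimes_{\cO(\h)}\mathbb{C}$ is the endomorphism ring of the tilting bundle $\cV_A|_{T^*\cB}$, which gives the last claim.
\end{proof}

\subsection{Threefold Flops}
The local system of \cite{DW}, attached to a $3$-fold flopping contraction with several curves, is another example singled out in \cite{BKS}. Let $R$ now be a complete local isolated compound Du Val singularity. By \cite[\S5, \S6.4]{W}, its minimal models $X_A$ are indexed by the chambers of a finite arrangement $\cH$, and adjacent chambers differ by the flop of one curve. Let $M_A$ be the module of global sections of Van den Bergh's tilting bundle on $X_A$ \cite{V}, normalised as in \cite{W}, so that $\Perf X_A\simeq\Perf\End_R(M_A)$.

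\begin{cor}
The categories $\Perf\End_R(\bigoplus_{A\geq C}M_A)$ form an $\cH$-schober, whose transports between adjacent chambers are the Bridgeland--Chen flop functors. Opposite faces give $4$-periodic semiorthogonal decompositions.
\end{cor}
\begin{proof}
For adjacent chambers, the flop functor is the equivalence $-\Lotimes_{\Lambda_B}H_{AB}$, by \cite[4.2, A.8]{W}. By \cite[4.6]{HW}, the derived tensor product of these bimodules along any minimal gallery from $A$ to $D$ is isomorphic to $H_{AD}$. This gives \ref{module setup}(a). If $B$ is between $A$ and $D$ then it lies on a minimal gallery, so the source of the map in \ref{module setup}(b) is a reflexive $R$-module in degree zero. That map is an isomorphism on the punctured spectrum, where all the $M_A$ are locally free, and hence it is an isomorphism. The result follows from \ref{abstract schober}.
\end{proof}

\end{document}
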